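# Equivariant multiplications on truncated Brown–Peterson spectra

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every cyclic $2$-group $G$ and every $m$, we construct a form of $BP^{((G))}\langle m\rangle$ that is an $\mathbb E_{\lambda+1}$-algebra over $MU^{((G))}$, where $\lambda$ is a faithful two-dimensional representation. For $G=C_2$ this gives $\mathbb E_{2\sigma+1}$-algebra forms of all the Real truncated Brown–Peterson spectra. These results follow from a necessary and sufficient condition for the existence of quotient algebras. We also prove that $BP_{\mathbb R}$ is an $\mathbb E_{2\rho}$-algebra.

## 1. Introduction

In this paper we use parametrized higher algebra to construct multiplications, including norm maps, on the truncated Brown–Peterson spectra of equivariant homotopy theory.

Everything is localized at $2$, and $\mathbb Z$ means $\mathbb Z_{(2)}$. Let $\sigma$ and $\rho=1+\sigma$ be the sign and regular representations of $C_2$. Let $G$ be a cyclic $2$-group of order $2g$ with generator $\gamma$, and put $MU^{((G))}=N_{C_2}^GMU_{\mathbb R}$. By Hill–Hopkins–Ravenel [HHR16, §5], there are classes $\bar r_j\in\pi^{C_2}_{j\rho}MU^{((G))}$ whose underlying classes $r_j$ satisfy
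$$\pi^e_*MU^{((G))}=\mathbb Z[\gamma^ir_j : 0\le i<g,\ j\ge1].$$
We call any such sequence a *system of generators*.

**Definition 1.0.1.** For $0\le m\le\infty$, let $I_m$ be the set of positive integers not of the form $2^a-1$ with $a\le m$. A *form of* $BP^{((G))}\langle m\rangle$ is a module
$$MU^{((G))}/(G\cdot\bar r_j: j\in I_m)$$
for some system of generators. For $G=C_2$ we write $BP_{\mathbb R}\langle m\rangle$.

These spectra give connective models for Lubin–Tate theories of height $mg$ with their $G$-actions [BHSZ21], but they are defined only as modules. The $G$-$\infty$-operads of Nardin–Shah [NS22] supply the structures one would like them to carry. An algebra over the little disks operad $\mathbb E_V$ of a representation $V$ [Hor19] has an underlying $\mathbb E_{\dim V}$-algebra, together with norms along the orbits that embed in $V$.

### 1.1. Summary of results

**Theorem A.** *For every cyclic $2$-group $G$ and every $0\le m\le\infty$, there is a form of $BP^{((G))}\langle m\rangle$ that is an $\mathbb E_V$-algebra in $MU^{((G))}$-modules for every $G$-representation $V$ whose restriction to $C_2$ is $2\sigma+1$.*

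We may take $V=\lambda+1$ with $\lambda$ a faithful rotation plane. Since this $V$ contains a trivial line, the fixed points for all subgroups of $G$ are $\mathbb E_1$-rings.

Theorem A comes from a general statement about quotients. Call a normed $C_2$-ring spectrum $U$ *polynomial* if it is connective and strongly even (Definition 2.2.1), and $\pi_*U^e$ is a polynomial ring over $\mathbb Z$ on generators of positive degree, finitely many in each degree. Let $\mathfrak q_j$ be the mod $2$ indecomposables of $\pi_*U^e$ in degree $2j$. There is a natural linear operation $\varphi:\mathfrak q_j\to\mathfrak q_{2j+1}$ (Definition 4.1.2). For a graded subspace $W\subset\mathfrak q$, a *quotient of type $W$* is a module $U/(\bar x_i)$, where the $\bar x_i\in\pi^{C_2}_{*\rho}U$ lift a basis of $W$.

**Theorem B.** *Let $U$ be polynomial, and let $W\subset\mathfrak q$ be a graded subspace on which $\varphi$ is injective. The following are equivalent.*

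1. $\varphi(W)\subset W$.
2. *The underlying module of some quotient of type $W$ is an $\mathbb E_2$-algebra over $U^e$.*
3. *Some quotient of type $W$ is an $\mathbb E_{2\sigma+1}$-algebra over $U$.*

In (2) and (3) the unit is the quotient map. Over the sphere, the same methods give one more dimension for the untruncated theory.

**Theorem C.** *$BP_{\mathbb R}$ admits an $\mathbb E_{2\rho}$-algebra structure, and it receives an $\mathbb E_{2\rho}$-map from $MU_{\mathbb R}$.*

**Warning 1.1.1.** As in the nonequivariant theorem of Hahn–Wilson, the generators in Theorem A are chosen during the proof. We make no claim about a system of generators fixed in advance. We also do not claim that the representations above are the largest possible.

### 1.2. Related work

Basterra–Mandell [BM13] proved that $BP$ is an $\mathbb E_4$-algebra retract of $MU$. Hahn–Wilson [HW22] constructed $\mathbb E_3$-$MU$-algebra forms of $BP\langle m\rangle$ and raised the question of a Real analogue. The problem of multiplications on $BP_{\mathbb R}$ also motivated Stewart's work on $G$-operads [Ste25].

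The closest equivariant results we know are due to Quinn–Zhu. They construct an $\mathbb E_\rho$-structure on $BP_{\mathbb R}$ [QZ26a] and ring involutions, that is $\mathbb E_\sigma$-structures, on quotients of Real bordism [QZ26b]. An $\mathbb E_\sigma$-structure does not provide a product on fixed points. To our knowledge, no associative multiplication on $BP^{((G))}\langle m\rangle$ was known for general $m$, even for $G=C_2$. In the other direction, many quotients of $MU^{((G))}$ admit no ring structure at all [BHLSZ22].

Several of our ideas are borrowed.

- Building a ring along its Postnikov tower by means of iterated bar constructions is the method of Basterra–Mandell [BM11, BM13]. See also [GKR18] for the relation between bar constructions and indecomposables.
- Hahn–Wilson observed that a polynomial first bar construction makes the third one even.
- The vanishing in Lemma 2.2.2 is a case of the gap phenomenon of [HHR16].
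- Quinn–Zhu also pass from $C_2$ to larger groups by taking norms.

The new ingredients are the equivariant computations in §3.3 and Lemma 5.1.2, and a construction of quotients that works over a general base and controls the indecomposables being killed. That control is what allows us to reach groups larger than $C_2$. Theorems A and B do not use the existence theorem of [HW22].

## 2. Normed filtrations

In this section we fix conventions and put the slice filtration in a form compatible with norms. We write $C=C_2$ and $\mathbf H=H\underline{\mathbb Z}$.

### 2.1. Conventions

We use the language of [NS22]. A *normed algebra* is a $C$-commutative algebra, and $N$ denotes the norm from the trivial group. Commutative orthogonal ring spectra such as $MU_{\mathbb R}$ define normed algebras [LLP25]. We use the following facts, which hold for all finite groups.

**(N1)** Genuine equivariant spectra form a presentable distributive equivariantly symmetric monoidal $\infty$-category. Modules over a normed algebra in such a category form another, and base change preserves tensor products and norms [BH21, §§7, 9], [QZ26a]; see also [HJS26]. In particular, $N$ preserves sifted colimits, and a cofiber sequence $X\to Y\to K$ gives a cofiber sequence
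$$\mathrm{Ind}(X\otimes K)\to\mathrm{cofib}(NX\to NY)\to NK.$$

**(N2)** Algebras over a one-colored operad in such a category are presentable and monadic over it. Limits and sifted colimits are computed on underlying objects, and free algebras are operadic left Kan extensions [NS22, 4.3.4, 5.1.3–5.1.5]. Algebras inherit tensor products and norms, and the forgetful functor preserves them [NS22, 5.3.4, 5.3.5].

### 2.2. Strongly even spectra and pure modules

**Definition 2.2.1.** A $C$-spectrum $X$ is *slice $2w$-connective* if $\Sigma^{-w\rho}X$ is connective. Put
$$F^wX=\Sigma^{w\rho}\tau_{\ge0}\Sigma^{-w\rho}X,\qquad \mathrm{gr}^wX=F^wX/F^{w+1}X.$$
A connective $X$ is *strongly even* [HM17] if $\mathrm{gr}^wX\simeq\Sigma^{w\rho}H\underline{M_w}$ for constant Mackey functors $\underline{M_w}$. An $\mathbf H$-module is *pure* if it is a sum of modules $\Sigma^{j\rho}\mathbf H$ with $j\ge0$, finitely many for each $j$.

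**Lemma 2.2.2.** *Let $M$ be a $\mathbb Z$-module.*

1. *For connective $X$, the space $\mathrm{Map}(X,H\underline M)$ is the discrete set $\mathrm{Hom}_C(\pi_0X^e,M)$.*
2. *For pure $Y$, we have $[Y,\Sigma^{j\rho+1}H\underline M]_{\mathbf H}=0$ and $[Y,\Sigma^{j\rho}H\underline M]_{\mathbf H}=\mathrm{Hom}(\pi_{2j}Y^e,M)$. Every extension of pure modules splits.*
3. *Suppose $X=X^0\leftarrow X^1\leftarrow\cdots$, where $X^w$ is slice $2w$-connective and $X^w/X^{w+1}\simeq\Sigma^{w\rho}H\underline{M_w}$. Then $X^w=F^wX$, so $X$ is strongly even, and $\pi^C_{j\rho}X\cong\pi_{2j}X^e$.*
4. *If a map of strongly even spectra is injective on underlying homotopy, its cofiber is strongly even. If it is bijective on underlying homotopy, it is an equivalence.*

*Proof.* Part (1) holds because the fixed point Mackey functor is right adjoint to evaluation at the free orbit.

For (2), we need $\pi^C_{c\rho-1}H\underline M=0$ for all $c$, and $\pi^C_{c\rho}H\underline M=0$ for $c\ne0$. For $c\le0$ this follows from connectivity. For $c>0$ these groups are $\tilde H^1$ and $\tilde H^0$ of $S^{c\rho}/C$ with coefficients in $M$, and that space is the suspension of a connected space.

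For (3), part (1) shows that the space of maps from a slice $2w$-connective spectrum to $X/X^w$ is contractible. This identifies the filtration and gives $\pi^C_{j\rho}X=\pi^C_{j\rho}\mathrm{gr}^jX=M_j$.

For (4), apply (3) to the cofibers of the maps on $F^w$. In the bijective case all the graded pieces vanish, so the cofiber is infinitely connective. ∎

### 2.3. Filtered and graded objects

Regard $\mathbb N$ as a constant $C$-poset, with tensor product given by addition and norm $w\mapsto2w$. Parametrized Day convolution [NS22, 3.2.6] gives distributive $C$-symmetric monoidal categories $\mathrm{Fil}$ and $\mathrm{Gr}$ of decreasingly filtered and of graded $C$-spectra. We call the index the *weight*, and write $X(w)$ for the object generated by $X$ in weight $w$.

The functors $X\mapsto X^0$ and $\mathrm{gr}:\mathrm{Fil}\to\mathrm{Gr}$ preserve colimits and are $C$-symmetric monoidal. For $\mathrm{gr}$, apply the universal property [NS22, 6.0.12] to the functor from $\mathbb N$ to graded pointed $C$-sets that sends $w$ to $S^0(w)$ and every nonidentity arrow to zero.

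**Construction 2.3.1.** The filtered objects $X$ with each $X^w$ slice $2w$-connective are closed under colimits, tensor products and norms. By distributivity this can be checked on cells, where it follows from $NS^j=S^{j\rho}$. On this subcategory, $X\mapsto X^0$ has the right adjoint $F$, which is therefore lax $C$-symmetric monoidal. So an algebra $A$ over a connective normed algebra $U$ gives a filtered algebra $FA$ over $FU$, and a graded algebra $\mathrm{gr}A$ over $\mathrm{gr}U$.

The localization $X\mapsto(X^w/X^{\max(w,r)})_w$ of $\mathrm{Fil}$ kills the localizing subcategory generated in weights $\geq r$. That subcategory is a tensor ideal closed under norms, so by (N1) the localization satisfies the criterion of [NS22, 2.9.2]. Hence for a filtered algebra $X$, the map $X^0\to X^0/X^r$ is a map of algebras.In particular, a polynomial $U$ has a normed map to $\mathrm{gr}^0U=\mathbf H$.

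Call a graded object $X$ *slice connective* if each $X_w$ is slice $2w$-connective, and *discrete* if $X_w\simeq\Sigma^{w\rho}H\underline{M_w}$. Put $X^\heartsuit=\bigoplus_w\pi_{2w}X_w^e$.

**Lemma 2.3.2.** *Let $\mathfrak U$ be a slice connective normed algebra in $\mathrm{Gr}$. Let $X,Y$ be discrete normed $\mathfrak U$-algebras, or discrete $\mathbb E_V$-algebras over $\mathfrak U$ with $\dim V\ge2$. Then the space of algebra maps $X\to Y$ is the set of graded $\mathfrak U^\heartsuit$-algebra maps $X^\heartsuit\to Y^\heartsuit$.*

*Proof.* Slice connective $\mathfrak U$-modules are closed under colimits, tensor products and norms. For such a module $X'$, the space $\mathrm{Map}_{\mathfrak U}(X',Y)$ is the set of equivariant $\mathfrak U^\heartsuit$-linear maps $X'^\heartsuit\to Y^\heartsuit$. Indeed, this is Lemma 2.2.2(1) for free modules, and both sides take colimits to limits.

So the relevant spaces of multimorphisms are discrete and are detected by $(-)^\heartsuit$, where every operation acts as an iterated product. Equivariance of a graded map $X^\heartsuit\to Y^\heartsuit$ is automatic, since $C$ acts by $(-1)^w$ in weight $w$ on both sides. ∎

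**Construction 2.3.3.** The objects $\Sigma^{w\rho}\mathbf H(w)$ are closed under tensor products and norms of graded $\mathbf H$-modules, and their mapping spaces are discrete and detected on underlying homotopy. Let $e_w$ be the standard underlying generators. The isomorphisms $\bigotimes e_{w_i}\mapsto e_{\sum w_i}$ are equivariant and compatible with composition. They therefore make $w\mapsto\Sigma^{w\rho}\mathbf H(w)$ a $C$-symmetric monoidal functor.

By [NS22, 6.0.12], it extends to a colimit-preserving $C$-symmetric monoidal functor from graded pointed $C$-spaces to graded $\mathbf H$-modules,
$$\Theta(K)_w=\Sigma^{w\rho}\mathbf H\wedge K_w .$$

Let $I$ be a set with positive weights $|i|$, having finitely many elements of each weight. For a pointed $C$-space $K$, put
$$\mathrm{Sym}_I(K)=\bigvee_{(a_i)}\ \bigwedge_{i\in I}K^{\wedge a_i}/\Sigma_{a_i},$$
using strict orbits, with the summand $(a_i)$ in weight $\sum a_i|i|$. Then $\mathfrak X_I=\Theta\,\mathrm{Sym}_I(S^0)$ is a discrete augmented normed $\mathbf H$-algebra with $\mathfrak X_I^\heartsuit=\mathbb Z[x_i:i\in I]$.

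## 3. Equivariant bar constructions

In this section we relate extensions of $\mathbb E_V$-algebras to iterated bar constructions, and compute the latter for polynomial algebras. Throughout, $V=L_1\oplus\dots\oplus L_d$ with each $L_i$ equal to $1$ or $\sigma$. We model $\mathbb E_V$ by little boxes in the cube $(-1,1)^d$. For an augmented algebra $B$, we write $\overline B$ for the augmentation ideal.

### 3.1. Bar constructions of free algebras

**Construction 3.1.1.** For an augmented $\mathbb E_L$-algebra $B$ with $L=1$ or $\sigma$, put
$$\mathrm{Bar}^1B=\mathbf 1\otimes_B\mathbf 1,\qquad \mathrm{Bar}^\sigma B=\mathbf 1\otimes_{NB^e}B.$$
Each is the realization of a simplicial object $B^{\otimes T_\bullet}$. For $L=1$, $T_q$ has $q$ elements. For $L=\sigma$, it has $2q+1$ elements and $C$ reverses their order. The pointed simplicial $C$-set $(T_\bullet)_+$ models $S^L$. On underlying objects both constructions give the usual bar construction, the second in edgewise subdivided form.

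Products of boxes define a bifunctor from $\mathbb E_L$ and $\mathbb E_{V'}$ to $\mathbb E_{L\oplus V'}$. So an $\mathbb E_{L\oplus V'}$-algebra is in particular an $\mathbb E_L$-algebra in $\mathbb E_{V'}$-algebras. By (N2), its bar construction is then an augmented $\mathbb E_{V'}$-algebra. Iterating defines $\mathrm{Bar}^V$.

The functor $\mathrm{Bar}^V$ preserves sifted colimits. It commutes with restriction to the trivial group and with colimit-preserving $C$-symmetric monoidal functors. The terms having a single nonunit factor give a natural *suspension map*
$$\Sigma^V\overline B\to\overline{\mathrm{Bar}}{}^VB.$$

**Proposition 3.1.2.** *Let $\mathrm{Free}(X)$ be the free $\mathbb E_V$-algebra on an $\mathbf H$-module $X$, augmented by $X\to0$. Then the suspension map restricts to an equivalence $\Sigma^VX\simeq\overline{\mathrm{Bar}}{}^V\mathrm{Free}(X)$.*

*Proof.* Let $\mathcal J$ be the poset of nonempty finite subsets of an open interval, under reverse inclusion. The evident functor $\mathcal J\to\Delta^{\mathrm{op}}$ is cofinal. To see this, note that its comma category at $[q]$ is the poset of simplices of the following complex: the vertices are pairs $(t,i)$ with $t$ in the interval and $i\in[q]$, and the simplices are chains that increase strictly in $t$ and weakly in $i$. Every finite subcomplex lies in the star of a vertex $(t,0)$ with $t$ small, so the complex is contractible.

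Thus $\mathrm{Bar}^V$ is a colimit over $\mathcal J^d$. An element $S=(S_i)$ determines walls in the cube. In the $i$th coordinate they lie at $S_i\subset(-1,1)$ if $L_i=1$, and at $\pm S_i$ with $S_i\subset(0,1)$ if $L_i=\sigma$. Their complement $O_S$ is an invariant union of boxes. Call a box *outer* if it touches the boundary of the cube, and *inner* otherwise. Then $\mathrm{Bar}^VB$ is the colimit of the tensor powers of $B$ indexed by the inner boxes. The transition maps multiply boxes that merge and apply the augmentation to boxes that become outer.

By the Kan extension formula, the tensor power of $\mathrm{Free}(X)$ indexed by all the boxes of $O_S$ is, naturally in $S$,
$$\bigoplus_n\mathrm{Conf}_n(O_S)_+\otimes_{\Sigma_n}X^{\otimes n}.$$
Here $K\mapsto K\otimes_{\Sigma_n}X^{\otimes n}$ denotes parametrized homotopy orbits, a colimit-preserving functor of the pointed $(C\times\Sigma_n)$-space $K$. Applying the augmentation in the outer boxes collapses the open subspace $\mathrm{Conf}^{\mathrm{out}}_n(O_S)$ of configurations that meet an outer box.

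The summands $n=0$ and $n=1$ contribute the unit and $\Sigma^VX$. For $n\ge2$, it suffices to show that both
$$\operatorname{colim}_S\mathrm{Conf}_n(O_S)\qquad\text{and}\qquad\operatorname{colim}_S\mathrm{Conf}^{\mathrm{out}}_n(O_S)$$
map by equivariant equivalences to $\mathrm{Conf}_n((-1,1)^d)$. We apply [HA, A.3.1] to each fixed point space. It reduces us to showing that, for each configuration $x$, the poset of those $S$ whose open set contains $x$ is weakly contractible.

In the first case this poset is $\prod_i\mathcal J_i$, where $\mathcal J_i$ consists of the $S_i$ whose walls avoid $x$. Each $\mathcal J_i$ is the poset of nonempty finite subsets of a nonempty set, so it is contractible.

In the second case, let $\mathcal O_i\subset\mathcal J_i$ consist of the $S_i$ for which some point of $x$ lies beyond the outermost walls in the $i$th coordinate. It is closed under passing to nonempty subsets. So the nerve we need is the domain of the pushout product of the inclusions $\mathcal O_i\subset\mathcal J_i$, and it suffices to find one contractible $\mathcal O_i$.

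Since $n\geq2$, some coordinate $i$ has minimum $u$ and maximum $v$ on $x$ with $u<v$.

- If $L_i=\sigma$, then $\mathcal O_i$ consists of the $S_i\in\mathcal J_i$ contained in $(0,\max(|u|,|v|))$. This is contractible.
- If $L_i=1$, then $\mathcal O_i$ is the union of the subposets defined by $S_i\subset(u,1)$ and by $S_i\subset(-1,v)$. Both are contractible, and so is their intersection. ∎

### 3.2. Extensions

For an augmented $\mathbb E_V$-algebra $B$ in $\mathbf H$-modules, put $QB=\Sigma^{-V}\overline{\mathrm{Bar}}{}^VB$. Suspension gives a natural map $\overline B\to QB$.

**Corollary 3.2.1.** *The functor $Q$ has a right adjoint $M\mapsto\mathbf H\ltimes M$, and the augmentation ideal of $\mathbf H\ltimes M$ is $M$. The algebra map adjoint to $\kappa:QB\to M$ is given on augmentation ideals by the composite $\overline B\to QB\to M$.*

*Proof.* The functor $Q$ preserves sifted colimits. By Proposition 3.1.2 it preserves finite coproducts of free algebras, and every algebra is a realization of free ones. So $Q$ preserves all colimits and has a right adjoint. The remaining claims follow by passing to right adjoints in the equivalence $\mathrm{id}\simeq Q\circ\mathrm{Free}$. ∎

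**Construction 3.2.2.** Let $U\to\mathbf H$ be a normed map, and let $A\to\mathbf H$ be a map of $\mathbb E_V$-algebras over $U$. Put $B=\mathbf H\otimes_UA$. A map $\kappa:QB\to\Sigma M$ gives an algebra map $A\to B\to\mathbf H\ltimes\Sigma M$. Define
$$A_\kappa=A\times_{\mathbf H\ltimes\Sigma M}\mathbf H.$$
This is an $\mathbb E_V$-algebra over $U$, and the fiber of $A_\kappa\to A$ is $M$. By Corollary 3.2.1, the map $\mathrm{fib}(U\to A)\to M$ induced by the unit of $A_\kappa$ is the desuspension of
$$A/U\to B/\mathbf H\simeq\overline B\to QB\xrightarrow{\kappa}\Sigma M.$$

### 3.3. Polynomial algebras

**Lemma 3.3.1.** *Both $\mathrm{Bar}^\rho\mathfrak X_I$ and $\mathrm{Bar}^\sigma(\mathbf H\otimes_{\mathfrak X_I}\mathbf H)$ are pure in each weight. On underlying homotopy, the suspension map for $\mathrm{Bar}^\rho\mathfrak X_I$ kills the decomposables of $\mathfrak X_I^\heartsuit$ and sends the span of the $x_i$ isomorphically onto a direct summand.*

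*Proof.* For a finite $C$-set $T$, the $T$-indexed smash power of $\mathrm{Sym}_I(S^0)$ is $\mathrm{Sym}_I(T_+)$, naturally in pointed maps. Realization of simplicial $C$-sets commutes with smash products, strict orbits and fixed points. Hence both objects are equivalent to $\Theta\,\mathrm{Sym}_I(S^1\wedge S^\sigma)$.

Identify $\rho$ with $\mathbb C$ under conjugation. The elementary symmetric polynomials give an equivariant homeomorphism $\mathbb C^a/\Sigma_a\cong\mathbb C^a$, so
$$(S^\rho)^{\wedge a}/\Sigma_a\cong S^{a\rho}.$$
This proves purity. On a monomial of length $a$, the suspension is a map $S^\rho\to S^{a\rho}$. It is the identity for $a=1$, and its underlying map is null for $a>1$. ∎

**Proposition 3.3.2.** *Let $P$ be an augmented $\mathbb E_\rho$-algebra in $\mathbf H$-modules that is pure and has $\pi_0P^e=\mathbb Z$.*

1. *Suppose $\pi_*P^e$ agrees with a polynomial ring through degree $2r$, where $r\geq1$. Then there are a pure module $Y$ and a map $\overline{\mathrm{Bar}}{}^\rho P\to Y$ such that the suspension $\pi_{2r}P^e\to\pi_{2r+2}Y^e$ is the projection to indecomposables followed by a split injection.*
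2. *If $\pi_*P^e$ is polynomial, then $\mathrm{Bar}^\rho P$ is pure.*

*Proof.* Put $X=\mathrm{Bar}^\rho(FP)$. This is a filtered module with $X^0=\mathrm{Bar}^\rho P$ and $\mathrm{gr}X=\mathrm{Bar}^\rho(\mathrm{gr}P)$. The algebra $\mathrm{gr}P$ is discrete. By Lemma 2.3.2, it receives an algebra map from some $\mathfrak X_I$ that is an equivalence in weights $\le r$.

The bar construction in weight $w$ depends only on weights $\le w$. So Lemma 3.3.1 describes $\mathrm{gr}^wX$ for $w\le r$. By Lemma 2.2.2(2), the module $Y=X^1/X^{r+1}$ is pure and has $\mathrm{gr}^rX$ as a summand. A class in $\pi_{2r}P^e$ lifts to $F^rP^e$, so its suspension is computed in $\mathrm{gr}^rX$. This proves (1).

In case (2), all $\mathrm{gr}^wX$ are pure and $X^w$ is slice $2w$-connective. So $X^0$ is the sum of the $\mathrm{gr}^wX$. ∎

## 4. The operation $\varphi$

This section is nonequivariant. Let $U$ be an $\mathbb E_\infty$-ring whose homotopy is polynomial over $\mathbb Z$ on generators of positive even degree, finitely many in each degree. We give degree $2j$ the weight $j$, and write $U_*$ for the homotopy ring and $U_+$ for its ideal of positive weight.

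### 4.1. Primitive elements

Let $0\le k\le\infty$, and let $x_i\in U_*$ lift a basis of a graded subspace $W\subset\mathfrak q$ in weights $\le k$. By Nakayama's lemma, the $x_i$ are part of a set of polynomial generators. Let $J$ be the ideal generated by the $x_i$ and all elements of weight $>k$. Let $D$ be the weight $k+1$ part of $U_*/(x_i)$. Then $J/(2,U_+)J$ is $W_j$ in weight $j\le k$, and is $D/2$ in weight $k+1$.

Suppose that $A$ is an $\mathbb E_2$-algebra over $U$ with $\pi_*A=U_*/J$. Put
$$B=\mathbb F_2\otimes_UA,\qquad\mathcal H(A)=\pi_*(\mathbb F_2\otimes_B\mathbb F_2).$$
Then $\mathcal H(A)$ is a connected Hopf algebra of finite type, commutative if $A$ is $\mathbb E_3$. An element $x\in J$ gives a class in $\pi_{|x|+1}(A/U)$, hence a class $sx\in\pi_*B$, and by suspension a class $s^2x\in\mathcal H(A)$.

**Lemma 4.1.1.** *In degrees $\le2k+4$, the map $s^2$ identifies $J/(2,U_+)J$ with the primitives of $\mathcal H(A)$.*

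*Proof.* The Postnikov filtrations of $U$ and $A$ give a multiplicative spectral sequence $\mathrm{Tor}^{U_*}(\mathbb F_2,U_*/J)\Rightarrow\pi_*B$.

The ring $U_*/(x_i)$ has Tor algebra $\Lambda(sx_i)$. Its ideal of weight $>k$ has $\mathrm{Tor}_t$ in weights $\ge k+1+t$. By the long exact sequence, the initial page is generated by $\mathrm{Tor}_1=J/(2,U_+)J$ in total degrees $\le2k+5$, and is exterior in total degrees $\le2k+4$.

Classes in $\mathrm{Tor}_1$ are permanent cycles, so no differential affects this range. Their squares vanish in $\pi_*B$, since a hidden extension would land in $\mathrm{Tor}_0$ in positive weight, which is zero. Thus $\pi_*B$ is exterior on the classes $sx$ through degree $2k+4$.

The bar spectral sequence of coalgebras $\mathrm{Tor}^{\pi_*B}(\mathbb F_2,\mathbb F_2)\Rightarrow\mathcal H(A)$ therefore begins, through degree $2k+5$, with the divided power coalgebra on the classes $s^2x$. This is concentrated in even degrees, so it survives. The leading term of a primitive is primitive, and hence lies in filtration one. Conversely, suspension classes are primitive. ∎

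For $A=\mathbb Z$ we may take $k=\infty$ and $W=\mathfrak q$. So the primitives of $\mathcal H(\mathbb Z)$ are exactly $s^2\mathfrak q$. The square of a primitive is primitive in characteristic $2$, which allows the following definition.

**Definition 4.1.2.** Define $\varphi:\mathfrak q_j\to\mathfrak q_{2j+1}$ by the equation $(s^2x)^2=s^2\varphi(x)$ in $\mathcal H(\mathbb Z)$.

This operation is linear and natural in $U$. For general $A$, the truncation $A\to\mathbb Z$ induces a Hopf algebra map $\mathcal H(A)\to\mathcal H(\mathbb Z)$. On primitives it is the evident map $J/(2,U_+)J\to\mathfrak q$.

**Proposition 4.1.3.** *Suppose that $A$ is $\mathbb E_3$, that $k<\infty$, and that $\varphi$ is injective on $W$. Then $\mathcal H(A)$ agrees with a polynomial algebra through degree $2k+4$.*

*Let $D'\subset D/2$ consist of those $x$ for which $s^2x$ is decomposable in $\mathcal H(A)$. Then $D/2\to\mathfrak q_{k+1}$ maps $D'$ isomorphically onto $\varphi(W_{k/2})$, which we interpret as zero if $k$ is odd or zero.*

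*Proof.* A nonzero primitive of degree $\le k+2$ is $s^2x$ for some nonzero $x\in W$. Its square is nonzero, because it maps to $s^2\varphi(x)$ in $\mathcal H(\mathbb Z)$.

It follows by induction on degree that squaring is injective in degrees $\le k+2$. Indeed, suppose it is injective below the degree of $z$, and that $z^2$ is primitive or zero. The reduced coproduct of $z$ then has square zero, so it vanishes and $z$ is primitive. In particular $z^2=0$ forces $z=0$.

By Borel's theorem [MM65, 7.11], $\mathcal H(A)$ is a tensor product of polynomial algebras and algebras $\mathbb F_2[z]/z^{2^a}$. By what we just showed, no such relation occurs in degree $\le2k+4$.

Finally, a decomposable primitive is a square [MM65, 4.21]. In degree $2k+4$, its square root is primitive by the argument above. So $s^2D'$ consists of the squares of the elements of $s^2W_{k/2}$. Mapping to $\mathcal H(\mathbb Z)$ gives the last claim. ∎

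### 4.2. Powers of $MU$

Let $U=MU^{\otimes g}$ be the underlying $\mathbb E_\infty$-ring of $MU^{((G))}$. The existence of a system of generators shows that each $\mathfrak q_j$ is free of rank one over
$$\Lambda=\mathbb F_2[\gamma]/(\gamma^g-1)=\mathbb F_2[\epsilon]/\epsilon^g.$$
By naturality, $\varphi$ is $\Lambda$-linear.

**Proposition 4.2.1.** *For $U=MU^{\otimes g}$, the map $\varphi:\mathfrak q_j\to\mathfrak q_{2j+1}$ is bijective for all $j\ge1$.*

*Proof.* The $\mathbb E_\infty$ Thom isomorphism identifies $\mathbb Z\otimes U$ with $\mathbb Z[BU^g]$. For this ring, $\mathcal H(\mathbb Z)=H_*(BSU^g;\mathbb F_2)$. Squaring is injective there, because the dual ring map on $H^*(BSU;\mathbb F_2)$ sends $c_{2i}$ to $c_i$ and so is surjective. Hence $\varphi$ is injective for $\mathbb Z\otimes U$.

Let $h:\mathfrak q(U)\to\mathfrak q(\mathbb Z\otimes U)$ be the Hurewicz map. It commutes with $\varphi$ and with $G$. By Milnor's computation for $MU$ and the Thom isomorphism for the other factors, $h$ has a one-dimensional kernel in weight $j$ if $j+1$ is a power of $2$, and is injective otherwise. In the injective case $\varphi$ is injective, hence bijective.

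Suppose then that $j+1$ is a power of $2$, and that $g\ge2$. The composite $\varphi h$ has rank $g-1$ on $\mathfrak q_j$. If $\varphi$ were not bijective, its image would lie in $\epsilon\,\mathfrak q_{2j+1}$. This subspace has dimension $g-1$ and contains the unique one-dimensional submodule, which is $\ker h$. So $h\varphi$ would have rank at most $g-2$, a contradiction.

The case $g=1$ follows because $MU$ is an $\mathbb E_\infty$-retract of $MU\otimes MU$. ∎

## 5. Quotient algebras

In this section we prove Theorems A and B. Let $U$ be a polynomial normed $C$-ring spectrum, write $U_*=\pi_*U^e$, and put $V=\sigma\oplus\rho$.

### 5.1. The inductive step

Fix $W\subset\mathfrak q$ such that $\varphi$ is injective on $W$ and $\varphi(W)\subset W$.

**Definition 5.1.1.** For $0\le k<\infty$, a *$k$-stage* is a strongly even $\mathbb E_V$-algebra $A$ over $U$, with an algebra map to $\mathbf H$, such that the unit identifies $\pi_*A^e$ with $U_*/J$. Here $J$ is generated by all elements of weight $>k$ and by lifts $x_i$ of a basis of $W_{\le k}$.

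For example, $\mathbf H$ is a $0$-stage. Given a $k$-stage $A$, we define $D$ as in §4.1 and put
$$B=\mathbf H\otimes_UA,\qquad P=\mathrm{Bar}^\sigma B.$$

**Lemma 5.1.2.** *There is a map $P\to P'$ of augmented $\mathbb E_\rho$-algebras in $\mathbf H$-modules such that $P'$ is pure and $\pi_iP^e\to\pi_iP'^e$ is bijective for $i\le2k+5$.*

*Proof.* Filter $B$ by $\mathbf H\otimes_{FU}FA$, and give $P$ the induced filtration $P^w$. Put $P'=P/P^{k+2}$, which is an algebra by Construction 2.3.1.

We first compare underlying homotopy. For $w>0$, the spectrum $\mathrm{gr}^wB^e$ is $(2w+1)$-connective, since $U_*\to\pi_*A^e$ is surjective. So $\mathrm{gr}^wP^e$ is $(2w+2)$-connective. Since $(P^w)^e$ is $2w$-connective, the filtration is complete, and $(P^{k+2})^e$ is $(2k+6)$-connective. This gives the claim about homotopy groups.

It remains to show that $\mathrm{gr}^wP$ is pure for $w\le k+1$. Complete $(x_i)_{i\in I}$ to a set of polynomial generators of $U_*$. By Lemma 2.3.2, we get a normed map $\mathfrak X_I\to\mathrm{gr}U$. The normed algebra
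$$\mathfrak T=\mathrm{gr}U\otimes_{\mathfrak X_I}\mathbf H$$
is discrete, with $\mathfrak T^\heartsuit=U_*/(x_i)$. The same lemma gives a map $\mathfrak T\to\mathrm{gr}A$ of $\mathbb E_V$-algebras over $\mathrm{gr}U$. Base change yields a map
$$\mathbf H\otimes_{\mathfrak X_I}\mathbf H\simeq\mathbf H\otimes_{\mathrm{gr}U}\mathfrak T\longrightarrow\mathrm{gr}B.$$
It is an equivalence in weights $\le k$. In weight $k+1$ its cofiber is $\Sigma\mathfrak T_{k+1}=\Sigma^{(k+1)\rho+1}H\underline D$.

Now apply $\mathrm{Bar}^\sigma$. The source becomes pure in each weight, by Lemma 3.3.1. The map is still an equivalence in weights $\le k$. In weight $k+1$, only the terms with a single nonunit factor contribute to the cofiber. So the cofiber is
$$\Sigma^\sigma\Sigma\mathfrak T_{k+1}=\Sigma^{(k+2)\rho}H\underline D,$$
which is pure because $D$ is free. Lemma 2.2.2(2) finishes the proof. ∎

**Proposition 5.1.3.** *For every $k$-stage $A$, there are a $(k+1)$-stage $A'$, with the same classes $x_i$ in weights $\le k$, and an algebra map $A'\to A$ whose fiber has the form $\Sigma^{(k+1)\rho}H\underline M$.*

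*Proof.* By Lemma 5.1.2, $\pi_*P'^e$ is free over $\mathbb Z$, and through degree $2k+4$ its reduction mod $2$ is $\mathcal H(A^e)$. By Proposition 4.1.3 and Nakayama's lemma, it is polynomial through that degree.

Apply Proposition 3.3.2(1) with $r=k+2$. We obtain a pure module $Y$ and a map
$$\Sigma^VQB=\overline{\mathrm{Bar}}{}^\rho P\to\overline{\mathrm{Bar}}{}^\rho P'\to Y.$$
Consider the composite of suspension maps
$$\theta:D\xrightarrow{s^2}\pi_{2k+4}P^e\to\pi_{2k+6}Y^e.$$
By Propositions 3.3.2 and 4.1.3, the kernel of $\theta$ mod $2$ is $D'$. It maps isomorphically onto $\varphi(W_{k/2})\subset W_{k+1}$.

Since $D/2\to\mathfrak q_{k+1}$ is surjective, we can choose a subspace $D''\subset D/2$ that contains $D'$ and maps isomorphically onto $W_{k+1}$. Let $M$ be a finitely generated free $\mathbb Z$-module with $M/2=(D/2)/D''$. Because $D'\subset D''$, the projection $D/2\to M/2$ extends along $\theta$ to $\pi_{2k+6}Y^e/2$. Lift this extension to a homomorphism
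$$\kappa_0:\pi_{2k+6}Y^e\to M.$$
Then $\kappa_0\theta:D\to M$ is surjective, and its kernel is a direct summand whose reduction mod $2$ is $D''$. Lift a basis of this kernel to $U_*$. These lifts are the new classes $x_i$, and they project to a basis of $W_{k+1}$.

By Lemma 2.2.2(2), $\kappa_0$ is induced by a map $Y\to\Sigma^{(k+3)\rho}H\underline M$. Since $V+1=2\rho$, we obtain
$$\kappa:QB\to\Sigma^{(k+1)\rho+1}H\underline M.$$
Put $A'=A_\kappa$. This algebra is strongly even by Lemma 2.2.2(3), and its underlying homotopy is that of $A$ together with $M$ in weight $k+1$. By Construction 3.2.2, its unit in weight $k+1$ is the projection onto $D$ followed by $\pm\kappa_0\theta$. So $A'$ is a $(k+1)$-stage. ∎

### 5.2. The quotient theorem

*Proof of Theorem B.* The implication (3)⇒(2) follows by passing to underlying algebras.

Suppose that $A$ is an algebra as in (2). By Lemma 4.1.1 with $k=\infty$, the primitives of $\mathcal H(A)$ are $s^2W$. They are closed under squaring, and $\mathcal H(A)\to\mathcal H(\mathbb Z)$ is multiplicative. This gives (1).

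Now assume (1). Proposition 5.1.3 gives a tower of $k$-stages starting from $\mathbf H$. Its limit $A$ is an $\mathbb E_V$-algebra over $U$. It is strongly even by Lemma 2.2.2(3), and $\pi_*A^e=U_*/(x_i)$, where the $x_i$ lift a basis of $W$.

By Lemma 2.2.2(3) again, each $x_i$ lifts uniquely to a class $\bar x_i\in\pi^C_{*\rho}U$, and this class maps to zero in $A$. So the unit extends over each $U/\bar x_i$. Since $V$ contains a trivial line, $A$ has a product, and we can multiply these extensions to obtain a map $U/(\bar x_i)\to A$.

The $x_i$ form a regular sequence, so the source is strongly even by Lemma 2.2.2(4) and passage to the colimit. The map is bijective on underlying homotopy, so it is an equivalence. ∎

### 5.3. Cyclic $2$-groups

*Proof of Theorem A.* Let $R=MU^{((G))}$ and $U=\mathrm{res}^G_CR\simeq MU_{\mathbb R}^{\otimes g}$. This normed ring is polynomial [HHR16, §§5–6].

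For $j=1$ and for even $j$, choose a generator $r_j$ of the $\Lambda$-module $\mathfrak q_j$. Define the others by $r_{2j+1}=\varphi(r_j)$. By Proposition 4.2.1, every $r_j$ is a generator.

Let $W$ be the $\mathbb F_2$-span of the $r_j$ with $j\in I_m$. The set $I_m$ is closed under $j\mapsto2j+1$, so $\varphi(W)\subset W$. Theorem B provides lifts $\bar r_j$ for $j\in I_m$ such that
$$A=U/(\bar r_j:j\in I_m)$$
is an $\mathbb E_{2\sigma+1}$-algebra over $U$. Choose the remaining lifts $\bar r_j$ arbitrarily. By Nakayama's lemma, we have a system of generators.

Modules over $R$ form a $G$-symmetric monoidal $G$-$\infty$-category whose restriction to $C$ is that of $U$-modules. Let $V$ be any $G$-representation that restricts to $2\sigma+1$. By (N2) for the operad $\mathbb E_V$, the norm of $A$ in this category,
$$R\otimes_{N_C^GU}N_C^GA,$$
is an $\mathbb E_V$-algebra.

Finally, write $A=U\otimes_{\mathbb S[\bar r]}\mathbb S$, where $\mathbb S[\bar r]$ is the smash product of the free associative algebras on the $\bar r_j$ with $j\in I_m$. The norm is then $R\otimes_{N_C^G\mathbb S[\bar r]}\mathbb S$. This is the definition of $R/(G\cdot\bar r_j:j\in I_m)$ in [HHR16, §2.4]. ∎

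## 6. The Real Brown–Peterson spectrum

In this section we prove Theorem C by lifting the idempotent of Basterra–Mandell. We now take $V=2\rho$ and work over the sphere. Put $R=MU_{\mathbb R}$, and let
$$R_k=R/F^{k+1}R,\qquad M_k=\mathrm{gr}^kR=\Sigma^{k\rho}H\underline{\pi_{2k}MU}.$$
The $R_k$ are normed algebras over $R_0=\mathbf H$, by Construction 2.3.1.

### 6.1. The slice tower

Say that a $C$-spectrum is *$(a,b)$-connective* if its underlying spectrum is $a$-connective and its geometric fixed points are $b$-connective.

**Lemma 6.1.1.** *Let $f:B\to B'$ be a map of augmented $\mathbb E_V$-algebras in $\mathbf H$-modules with $(2,1)$-connective augmentation ideals. Suppose that $K=\mathrm{cofib}(f)$ is $(a,b)$-connective, with $a\ge\max(b,2)$. Then the cofiber of $K\to\mathrm{cofib}(Qf)$ is $(a+2,b+1)$-connective.*

*Proof.* We show that the cofiber of $\Sigma^LK\to\mathrm{cofib}(\mathrm{Bar}^Lf)$ is the $L$-fold suspension of an $(a+2,b+1)$-connective module, for $L=1$ and $L=\sigma$. The hypotheses then hold again for $\mathrm{Bar}^Lf$, and the lemma follows by iteration.

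Use the skeletal filtration, modulo the terms with a single nonunit factor.

For $L=1$, the remaining terms are $\Sigma^q\overline B^{\otimes q}$ with $q\ge2$. The cofiber of $f$ on each is $(a+4,b+3)$-connective.

For $L=\sigma$, each remaining term is an at least one-fold suspension either of $N\overline B$, or of a product of at least two factors among $\overline B$, $\mathrm{Ind}\,\overline B$ and $N\overline B$. By (N1), the cofiber of $f$ on $N\overline B$ is $(a+2,a)$-connective. On the products it is $(a+2,b+1)$-connective. After suspension, all of these are $(a+3,b+1)$-connective, as required. ∎

**Lemma 6.1.2.** *For $k\ge1$, the map $R_k\to R_{k-1}$ is a pullback of $\mathbf H\to\mathbf H\ltimes\Sigma M_k$ in $\mathbb E_V$-algebras.*

*Proof.* Let $f:\mathbf H\otimes R_k\to\mathbf H\otimes R_{k-1}$ be the induced map. Each $R_j/\mathbb S$ is $(2,1)$-connective, and $K=\mathbf H\otimes\Sigma M_k$ is $(2k+1,k+1)$-connective. By Lemma 6.1.1, the cofiber $E$ of $K\to\mathrm{cofib}(Qf)$ is $(2k+3,k+2)$-connective.

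So $\Sigma^{-k\rho-2}E$ is connective, and its underlying $\pi_0$ vanishes. Lemma 2.2.2(1) gives $[E,\Sigma^2M_k]_{\mathbf H}=0$. Hence the action map $K\to\Sigma M_k$ extends over $\mathrm{cofib}(Qf)$. By adjunction, this extension defines a commutative square of algebras
$$\begin{array}{ccc}R_k&\to&\mathbf H\\ \downarrow&&\downarrow\\ R_{k-1}&\to&\mathbf H\ltimes\Sigma M_k.\end{array}$$
It induces the identity of $\Sigma M_k$ on vertical cofibers, so it is a pullback. ∎

### 6.2. Lifting the idempotent

**Proposition 6.2.1.** *For every $\mathbb E_4$-map $e:MU\to MU$, there is an $\mathbb E_{2\rho}$-map $\bar e:R\to R$ that induces $e_*$ on underlying homotopy.*

*Proof.* The Schubert cells of $R$ are of the form $S^{j\rho}$, so $\mathbf H\otimes R$ is pure by Lemma 2.2.2(2). Its underlying homotopy is polynomial, so $\mathrm{Bar}^\rho(\mathbf H\otimes R)$ is pure by Proposition 3.3.2(2).

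The underlying homotopy of this $\mathbb E_\rho$-algebra is $H_*(BSU;\mathbb Z)$. This ring is torsion-free, and its mod $2$ reduction is polynomial by Borel's theorem and the proof of Proposition 4.2.1. So it is polynomial, and Proposition 3.3.2(2) applies again. It follows that $Y=Q(\mathbf H\otimes R)$ is a sum of modules $\Sigma^{j\rho}\mathbf H$.

We construct $\mathbb E_V$-maps $\bar e_k:R\to R_k$ whose underlying maps are homotopic to the truncations of $e$. Start with the truncation $R\to\mathbf H$.

By Lemma 6.1.2, lifts of $\bar e_{k-1}$ are nullhomotopies of a map $Y\to\Sigma M_k$. By Lemma 2.2.2(2) they exist, and their homotopy classes form a torsor under $[Y,M_k]_{\mathbf H}$. The constructions $Q$ and $\mathbf H\ltimes(-)$ commute with restriction to the trivial group. So lifts of the underlying map form a torsor under $[Y^e,M_k^e]_{\mathbb Z}$, compatibly with restriction.

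The restriction map between these two groups is bijective, again by Lemma 2.2.2(2). We may therefore choose $\bar e_k$ to lift the next truncation of $e$. Take $\bar e=\lim\bar e_k$. ∎

*Proof of Theorem C.* By [BM13], there are $\mathbb E_4$-maps $BP\to MU\to BP$ whose composite is an equivalence. After adjusting by that equivalence, the other composite is a homotopy idempotent $e$ of $MU$.

Lift $e$ to $\bar e$ by Proposition 6.2.1, and let $A$ be the sequential colimit of $R$ along $\bar e$. Then $A$ is an $\mathbb E_{2\rho}$-algebra that receives an $\mathbb E_{2\rho}$-map from $R$. It is strongly even, and its underlying spectrum is $BP$.

The spectrum $BP_{\mathbb R}$ is a unital retract of $MU_{\mathbb R}$ [HK01], so it is strongly even. The composite $BP_{\mathbb R}\to MU_{\mathbb R}\to A$ induces a self-map of $BP$ that is the identity on $\pi_0$. Since $H^*(BP;\mathbb F_2)$ is a cyclic module over the Steenrod algebra, this self-map is an equivalence. By Lemma 2.2.2(4), $BP_{\mathbb R}\simeq A$. ∎
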